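# Arctic curves of the twenty-vertex model: a tangent method without monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the arctic curve predicted by Debin, Di Francesco and Guitter for the uniform twenty-vertex model with domain-wall boundary conditions, and for all integrable weights that are symmetric between rows and columns. For the other integrable weights we prove the predicted curve apart from two end pieces. The same argument proves the Colomo–Pronko conjecture on the outer arctic curve of the domain-wall six-vertex model for all positive weights with $\Delta<1$.

## 1. Introduction

### 1.1 Previous results

The six-vertex and twenty-vertex models are the ice models on the square and triangular lattices. With domain-wall boundary conditions they are expected to freeze near the boundary of a large square. The limit of the frozen boundary is the *arctic curve*.

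**Twenty vertices.** The domain-wall model was introduced by Di Francesco and Guitter [DG]. Debin, Di Francesco and Guitter [DDG, Theorem 5.1] derived an explicit arctic curve, made of six arcs, by the nonrigorous tangent method of Colomo and Sportiello [CS]. I know of no proof of this prediction, even for uniform weights. The model is listed among the future directions in [LZ, §1.6].

**Six vertices.** Let $\Delta=(a^2+b^2-c^2)/2ab$. The outer arctic curve was predicted by Colomo and Pronko [CP] and, for $\Delta<-1$, by Colomo, Pronko and Zinn-Justin [CPZ]. The case $\Delta=0$ goes back to [JPS], and Aggarwal [A] proved the case $a=b=c$. The best result is that of Liao and Zhang [LZ]. They prove the prediction, together with Airy fluctuations, for $a,b\le c$, which forces $\Delta\le 1/2$. Gorin and Liechty [GL] treat the tangency points for all $\Delta<1$. Bufetov [Bu] has announced the limit shape of the height function for $\Delta<-1$ and $-1<\Delta\le1/2$.

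The proofs in [A] and [LZ] use stochastic monotonicity. The six-vertex model attached to the uniform twenty-vertex model has weights $(1,\sqrt2,1)$ and $\Delta=1/\sqrt2$, so none of these works gives its arctic curve.

### 1.2 The models

Let $s(w)$ be one of $\sin w$, $w$, $\sinh w$. Let $\kappa>0$, with $\kappa<\pi$ in the first case. Our models live on directed lines carrying real parameters. Each edge is occupied or empty, and each vertex has equally many occupied incoming and outgoing edges. A crossing of two lines whose parameters differ by $w\in(0,\kappa)$ has weight

- $a=s(\kappa-w)$ if it is empty or full;
- $b=s(w)$ if one path goes straight through it;
- $c=s(\kappa)$ if one path turns at it.

Every positive triple with $\Delta<1$ is proportional to such a triple. A point where three lines meet is perturbed into a small triangle, and the weight is summed over the inner edges. By the Yang–Baxter equation [Ba], the two ways of doing this agree. A configuration has probability proportional to the product of its weights. The vertex set is $\{1,\dots,n\}^2$, rescaled to the unit square when we take limits.

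**The twenty-vertex model.** Let $u_1,u_2,u_3>0$ have sum $\kappa$. Rows point east, diagonals $x+y=m$ point south-east, and columns point south. Their parameters are $0$, $u_1$ and $u_1+u_2$. The occupied boundary edges are the west ends of the rows, the south ends of the columns, and both ends of the diagonals with $m\le n+1$ (DWBC1) or $m\le n$ (DWBC2).

For $s=\sin$ these are exactly the weights of [DDG]. In their notation $\kappa=\pi-2\eta$ and $u_{1,2}=(\lambda-\eta\mp\mu)/2$. The uniform measure is $u_1=u_2=u_3=\pi/4$.

**Three path models.** Rows point east and have parameter $0$. Columns point north and have parameter $u\in(0,\kappa)$. In models II and III, half of the square also carries diagonals with parameter $d$; the longest diagonal may be included or not. The west ends of the rows and the north ends of the columns are occupied, and all other ends are empty. The table also defines a region $\Omega$ of the unit square, a function $\nu$ and an interval $\Theta$. Here $\theta_*=(\kappa+u)/2$.

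| Model | Diagonals (in $\Omega$) | $\Omega$ | $\nu(x,y)$ | $\Theta$ |
|---|---|---|---|---|
| I | none; put $d=0$ | the square | $0$ | $(u,\kappa)$ |
| II | direction $(1,1)$, $0<d<u$ | $x\ge y$ | $(x-y)_+$ | $(u,\kappa)$ |
| III | direction $(1,-1)$, $u-\kappa<d<0$ | $x+y\ge1$ | $-(x+y-1)_+$ | $(u,\min(\kappa+d,\theta_*))$ |

Model I is the domain-wall six-vertex model. In each model the occupied edges form noncrossing paths $p_1,\dots,p_n$, where $p_j$ runs from row $j$ to column $n+1-j$. Everything to the right of $p_1$ is empty.

### 1.3 Results

Put
$$\beta(w)=\frac{s(w)}{s(\kappa-w)},\qquad q(w)=(\log\beta)'(w)=\frac{s(\kappa)}{s(w)s(\kappa-w)},\qquad r(w)=\log\frac{\vartheta(w)}{s(w)}.$$
Here $\vartheta(w)=\sin(\pi w/\kappa)$ if $s(w)$ is $\sin w$ or $w$. If $s=\sinh$, then
$$\vartheta(w)=e^{-w^2/\kappa}\sinh w\prod_{m\ge1}(1-e^{2w-2m\kappa})(1-e^{-2w-2m\kappa}),$$
which is a constant multiple of Jacobi's $\theta_1(\pi w/\kappa)$ with nome $e^{-\pi^2/\kappa}$. Define
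$$S_\theta(x,y)=(1-y)\log\beta(\theta)-(1-x)\log\beta(\theta-u)+\nu(x,y)\log\beta(\theta-d)+r(\theta)-r(\theta-u),$$
$$L_\theta(x,y)=\partial_\theta S_\theta=(1-y)q(\theta)-(1-x)q(\theta-u)+\nu(x,y)q(\theta-d)+r'(\theta)-r'(\theta-u).$$
On $\Omega$ the function $L_\theta$ is affine. Using this affine expression, let $\Gamma(\theta)$ be the solution of $L_\theta=\partial_\theta L_\theta=0$. Section 2.2 shows that it is unique and extends continuously to $\overline\Theta$.

Let $P_*$ be the point $\Gamma(\theta_*)$ of model I with the same $u$. Let $\mathcal C$ be the union of

- the segment to $\Gamma(\sup\Theta)$ from $(0,0)$ in models I and II, and from $P_*$ in model III;
- the arc $\Gamma(\overline\Theta)$;
- the segment from $\Gamma(u)$ to $(1,1)$.

Both segments lie in $\partial\Omega$. We write *w.o.p.* (with overwhelming probability) for "with probability at least $1-e^{-\gamma n}$, for some $\gamma>0$ and all large $n$". *Convergence* of a random set means that, for every $\varepsilon>0$, it is w.o.p. within Hausdorff distance $\varepsilon$ of its limit.

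**Theorem 1.** *Fix $j\ge1$. In models I and II the rescaled path $p_j$ converges to $\mathcal C$. In model III its part in $\Omega$ converges to $\mathcal C$.*

For model I, $\Gamma$ is the arc predicted in [CP, CPZ]. The other three corners follow by reflections, which exchange $u$ and $\kappa-u$. So the Colomo–Pronko conjecture holds for all positive weights with $\Delta<1$.

In the twenty-vertex model, call the vertices on diagonals with empty ends the *upper half*. It has three frozen states: no edge occupied, exactly the vertical edges occupied, and exactly the horizontal edges occupied. A *defect* for such a state is an edge that differs from it. The *frozen regions* are the parts of the upper half that can be reached, without leaving it or crossing a defect, from the north-east corner, the east side and the north side, respectively. The *frozen boundary* of a region is the set of defects adjacent to it.

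**Theorem 2.** *For all $u_1,u_2,u_3$ and both boundary conditions, the three frozen boundaries converge, respectively, to:*

1. *the curve $\mathcal C$ of model II with $(u,d)=(u_1+u_2,u_1)$, reflected by $y\mapsto1-y$;*
2. *the curve $\mathcal C$ of model III with $(u,d)=(u_3,-u_1)$;*
3. *the curve $\mathcal C$ of model III with $(u,d)=(u_3,-u_2)$, reflected by $x\leftrightarrow y$.*

*In the lower half the same holds after rotating by $180^\circ$ and exchanging occupied and empty edges.*

If $u_1=u_2$, the six arcs join into a closed curve, which is the entire curve predicted in [DDG]. For the uniform measure it touches the east side at height $2/(3\sqrt3)$.

**What is not proved.** If $u_1\ne u_2$, two of the six predicted arcs continue across the main diagonal, with parameter $\theta_*<\theta<\kappa+d$. We do not treat these two continuations. As in [A], the results concern the frozen regions attached to the boundary.

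### 1.4 Method

We follow the plan of [A]. We add paths in the frozen region, compute their total weight from a partition function, and use the Gibbs property to show that free paths are straight and that neighbouring paths stay close.

To dispense with monotonicity we move $k$ paths at once, where $k$ is a large constant. Their interaction with the other paths changes the weight by $e^{O(n)}$, uniformly in $k$, while a misplaced frozen boundary changes it by $e^{\gamma kn}$. For the same reason, partition functions are needed only up to $e^{O(n)}$. The interaction among the $k$ paths is controlled by positive harmonic functions coming from the Yang–Baxter equation.

## 2. Preliminaries

From now on divide the weights at each crossing by $a$. Empty and full crossings have weight $1$, and straight ones have weight $\beta(w)$.

### 2.1 Sliding diagonals

We use the unravelling argument of [DG]. Suppose a grid is crossed by diagonals that all cut off the same corner. By the Yang–Baxter equation, the diagonal nearest that corner can be slid across the row–column crossings, one at a time, until it runs around the corner outside the grid. There the boundary conditions force the state of all its edges. It can then be deleted at the price of a constant factor, and we repeat with the next diagonal.

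- A twenty-vertex diagonal with occupied ends comes to cross the occupied west and south ends. The factor is $1$.
- A diagonal of model II comes to cross the empty south and east ends. The factor is $1$.
- A diagonal of model III comes to cross the occupied north ends and the empty east ends, and it stays empty. The factor is $\prod\beta(\alpha-d)$, over the parameters $\alpha$ of the columns it crosses.

These moves do not involve the other half of the square, so the law of the configuration there is unchanged. In particular, **models I and III have the same law in the lower half.**

**Proof of Theorem 2 from Theorem 1.** Delete the diagonals with occupied ends. After the reflection $y\mapsto n+1-y$, what remains is model II with $(u,d)=(u_1+u_2,u_1)$.

Alternatively, reverse the columns and exchange occupied and empty on them. At crossings with a column this exchanges $a$ and $b$, that is, $w$ and $\kappa-w$. The result is model III with $(u,d)=(u_3,-u_1)$.

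In both cases the defects become the occupied edges, and the frozen boundary is the part of $p_1$ in the half with diagonals. This proves (1) and (2). The reflection $x\leftrightarrow y$ exchanges $u_1$ and $u_2$ and gives (3). Rotation by $180^\circ$, with occupied and empty exchanged, preserves the weights and exchanges DWBC1 and DWBC2. ∎

### 2.2 The functions $L_\theta$

The function $r$ is even and analytic on $(-\kappa,\kappa)$, and it is strictly concave. In the first two cases this holds because $r''(w)=s(w)^{-2}-(\pi/\kappa)^2\sin^{-2}(\pi w/\kappa)<0$ for $w\ne0$. In the third it holds term by term. Since $\vartheta(\kappa-w)=\vartheta(w)$,
$$r(\kappa-w)=r(w)+\log\beta(w),\qquad q(w)+r'(w)=-r'(\kappa-w).\tag{1}$$
Therefore
$$\begin{aligned}&L_\theta(0,0)=r'(\kappa+u-\theta)-r'(\kappa-\theta)<0,\\ &L_\theta(0,1),\ L_\theta(1,1)\le r'(\theta)-r'(\theta-u)<0,\\ &L_\theta(1,0)\ge-r'(\kappa-\theta)-r'(\theta-u)>0.\end{aligned}\tag{2}$$

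The leftmost step is $e_L=(0,1)$. The rightmost step $e_R$ is $(1,0)$ in models I and II, and $(1,-1)$ in model III. The third step, if there is one, is $e_L+e_R$. Define linear coordinates, time $\tau$ and position $X$, by
$$\tau(e_L)=\tau(e_R)=1,\qquad X(e_R)=-X(e_L)=2.$$

Let $\widehat\Theta=(u,\kappa+\min(d,0))$, which contains $\Theta$. For $\theta\in\widehat\Theta$ put $D_\theta=\sum_\alpha q(\theta-\alpha)e_\alpha$, where the sum is over the families of lines, with parameters $\alpha$ and steps $e_\alpha$. On $\Omega$ we have $L_\theta(z)=\det(z,D_\theta)+\text{const}$. Since $\log q$ is strictly convex,
$$\det(D_\theta,D_\theta')=\sum_{\alpha<\alpha'}\det(e_\alpha,e_{\alpha'})\big[q(\theta-\alpha)q'(\theta-\alpha')-q'(\theta-\alpha)q(\theta-\alpha')\big]<0.$$
So $\Gamma(\theta)$ is well defined, and $D_\theta$ turns strictly from the direction $e_L$ to the direction $e_R$. Write $S_\theta=A(\theta)X-B(\theta)\tau+\text{const}$ on $\Omega$. Then
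$$L_\theta=A'(\theta)\,(X-v(\theta)\tau)+\text{const},\tag{3}$$
where $A'>0$ and $v=B'/A'$ is an increasing bijection from $\widehat\Theta$ to $(-2,2)$.

At $\theta=u$ the quotient $L_\theta/q(\theta-u)$ is analytic and equals $x-1$, and its $\theta$-derivative is nonconstant in $y$. Hence $\Gamma$ has a limit there, on the line $x=1$. In the same way, using (1), $\Gamma(\kappa)$ exists and lies on $y=0$ in models I and II, and $\Gamma(\kappa+d)$ exists and lies on $x+y=1$ in model III.

In model I, (1) gives $L_{\kappa+u-\theta}(1-y,1-x)=L_\theta(x,y)$. So $P_*$ lies on $x+y=1$, where the function $\nu$ of model III vanishes. Hence $\Gamma(\theta_*)=P_*$ also in model III, provided $\theta_*\le\kappa+d$.

By (1), arcs (1) and (2) of Theorem 2 meet the east side at the same height $-r'(u_1+u_2)/(q(u_1+u_2)+q(u_2))$. With the preceding paragraph, this shows that the six arcs close up when $u_1=u_2$.

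## 3. Partition functions up to $e^{O(n)}$

**Lemma 3.** *Consider the $N\times N$ domain-wall six-vertex model with row parameters $\alpha_i$ and column parameters $\alpha'_j$, where all $w_{ij}=\alpha_j'-\alpha_i$ lie in $(0,\kappa)$. Its partition function satisfies*
$$\log Z=\sum_{i<j}\big[r(\alpha_i-\alpha_j)+r(\alpha_i'-\alpha_j')\big]-\sum_{i,j}r(w_{ij})+O(N),$$
*with a constant depending only on $s$ and $\kappa$.*

*Proof.* By continuity we may take the parameters distinct. The Izergin–Korepin formula [I] reads
$$Z=\frac{\prod_{i,j}s(w_{ij})}{\prod_{i<j}|s(\alpha_i-\alpha_j)s(\alpha_i'-\alpha_j')|}\,\big|\det[q(w_{ij})]\big|.$$
As in [Z], write $q(w)=\int e^{-wt}m(t)\,d\sigma(t)$, where:

- for $s=\sin$, $\sigma$ is Lebesgue measure and $m(t)=(e^{\pi t}-e^{\kappa t})/(e^{\pi t}-1)$;
- for $s(w)=w$, $\sigma$ is Lebesgue measure and $m(t)=\min(1,e^{\kappa t})$;
- for $s=\sinh$, $\sigma$ is twice the counting measure on $2\mathbb Z$ and $m(t)=\min(1,e^{\kappa t})$.

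By Andréief's identity,
$$\det[q(w_{ij})]=\frac1{N!}\int\det[e^{\alpha_it_l}]\det[e^{-\alpha_j't_l}]\prod_l m(t_l)\,d\sigma(t_l).$$
The product of the two determinants has constant sign, because the kernel $e^{\alpha t}$ is totally positive. In all three cases $m$ is within constant factors of $m_0(t)=1/(1+e^{-\kappa t})$. So replacing $m$ by $m_0$ changes the determinant by a factor $e^{O(N)}$. (A comparison with a solvable weight is also used, at a finer level, in [LZ].)

The transform of $m_0$ is $\chi(w)/\vartheta(w)$. In the first two cases $\chi=\pi/\kappa$. In the third, the transform is $\sum_{l\in\mathbb Z} e^{l(\kappa-2w)}/\cosh l\kappa$, the Fourier series of the elliptic function dn, and $\chi$ is a constant multiple of $\theta_4(\pi w/\kappa)$. Thus $\chi$ is always bounded above and below by positive constants on $\mathbb R$. The determinant identities of Cauchy and Frobenius [F] give
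$$\left|\det\frac{\chi(w_{ij})}{\vartheta(w_{ij})}\right|=\chi(0)^{N-1}\chi\Big(\sum_iw_{ii}\Big)\frac{\prod_{i<j}|\vartheta(\alpha_i-\alpha_j)\vartheta(\alpha_i'-\alpha_j')|}{\prod_{i,j}\vartheta(w_{ij})}.$$
The lemma follows. ∎

Now let $Z$ be the partition function of model I, II or III. Fix $k$, and fix $\theta<\theta'$ in $\Theta$. We define two modified partition functions.

- For $Z'$, keep the rectangle $x\le n-k$ and the lines through it. The lines leaving it to the east then cross, in unchanged order, $k$ new columns of parameter $\theta$.
- For $Z''$, keep the whole square and add $k$ such columns. Also add $k$ rows of parameter $\theta'-\kappa$ below the square. They cross all lines entering from the south, and then the new columns.

New rows are occupied at their west ends and new columns at their north ends. Their other ends are empty. All parameter differences lie in $(0,\kappa)$, so all weights are positive.

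Put $z_-=(0,0)$ and $z_+=(1,1)$. Slide out the diagonals and apply Lemma 3. Each new column contributes $-nS_\theta(z_+)$ to the logarithm of the partition function. By (1), each new row contributes $nS_{\theta'}(z_-)$. Hence, for large $n$,
$$\log(Z'/Z)\le kn\,[S_u(z_+)-S_\theta(z_+)]+C_0n,\tag{4}$$
$$\log(Z''/Z)\le kn\,[S_{\theta'}(z_-)-S_\theta(z_+)]+C_0n.\tag{5}$$
Here $S_u(z_+)=\lim_{\theta\downarrow u}S_\theta(z_+)$ is finite, and **$C_0$ does not depend on $k$.**

## 4. Finitely many paths

In this section constants may depend on the number of paths and on a compact subset of $\widehat\Theta$ containing the parameters.

### 4.1 Positive harmonic functions

Extend the $N$ lines of the model to the whole plane. Call a set $U$ of vertices of this arrangement *closed* if, with each vertex, it contains all earlier vertices on the lines through that vertex. The *cut* of $U$ consists of one edge of each line, the first one after its vertices in $U$. The edges of a cut are ordered from left to right. Adding one vertex to $U$ reverses the order of two or three consecutive lines.

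A *state* is a set of $k$ edges of a cut, called particles. Its diameter is measured along the cut. The *free weight* of a trajectory of states is its weight when no other paths are present. Let $W(\mathbf x,\mathbf y)$ be the total free weight of trajectories from $\mathbf x$ to a state $\mathbf y$ on a later cut.

For $\theta\in\widehat\Theta$ let
$$g_\theta(e)=\sum_\ell\log\beta(\theta-\alpha_\ell),$$
summed over the lines $\ell$ that have $e$ on their right. These are the lines to the left of $e$ on any cut. Since $q>0$, the function $\partial_\theta g_\theta$ increases from left to right along every cut. For edges $e,e'$ of the square at rescaled positions $z,z'$, counting lines gives
$$g_\theta(e)-g_\theta(e')=n\,[S_\theta(z)-S_\theta(z')]+O(1),\tag{6}$$
and the same holds for the $\theta$-derivatives.

Immediately after a cut in state $\mathbf x$, let $k$ auxiliary lines cross all the lines from right to left. They start empty and end occupied, and the original lines are empty after crossing them. The first $k-1$ auxiliary lines have parameter $\theta$, and the last has parameter $\theta'$. Let $\Psi_{\theta,\theta'}(\mathbf x)$ be the total weight of these crossings, and put $\Psi_\theta=\Psi_{\theta,\theta}$. These are the vectors of the algebraic Bethe ansatz.

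**Lemma 4.** *For any later cut, $\Psi_{\theta,\theta'}(\mathbf x)=\sum_{\mathbf y}W(\mathbf x,\mathbf y)\Psi_{\theta,\theta'}(\mathbf y)$. Moreover,*
$$C^{-1}\le\frac{\Psi_{\theta,\theta'}(\mathbf x)}{\exp\big(\sum_{e\in\mathbf x}g_\theta(e)+\max_{e\in\mathbf x}(g_{\theta'}-g_\theta)(e)\big)}\le C(1+\operatorname{diam}\mathbf x)^{k^2}.$$

*Proof.* By the Yang–Baxter equation, a vertex placed before the auxiliary lines can be moved after them. There it is empty and has weight $1$. This proves the identity.

Each auxiliary line turns particles $x_1>\dots>x_l$ into particles $y_1>\dots>y_{l-1}$ with $x_i\ge y_i\ge x_{i+1}$, and every such choice is allowed. The auxiliary line is occupied between $x_i$ and $y_i$, and to the left of $x_l$. If its parameter is $\theta$, its weight is therefore $\exp(\sum g_\theta(x_i)-\sum g_\theta(y_i))$, up to a bounded factor from the at most $2k$ crossings that involve particles.

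The product over the auxiliary lines telescopes to $\exp(\sum_{e\in\mathbf x}g_\theta(e)+(g_{\theta'}-g_\theta)(f))$, where $f$ is the particle met by the last line. There are at most $(1+\operatorname{diam}\mathbf x)^{k^2}$ patterns. The edge $f$ lies between the extreme particles of $\mathbf x$ and can equal either of them. Since $g_{\theta'}-g_\theta$ is monotone along the cut, the bounds follow. ∎

**Lemma 5.** *Fix an increasing sequence of cuts and a state $\mathbf x$ on the first. Give each trajectory from $\mathbf x$ the mass (free weight) $\times\ \Psi_\theta$(final state). Consider the trajectories along which all values of $\partial_\theta g_\theta$ stay within $N^{2/3}$ of the interval spanned by its values on $\mathbf x$. For large $N$, their total mass is at least $\Psi_\theta(\mathbf x)/2$.*

*Proof.* By Lemma 4, the masses divided by $\Psi_\theta(\mathbf x)$ form the law of a Markov chain $(\mathbf x_t)$, and $R_t=\Psi_{\theta,\theta'}(\mathbf x_t)/\Psi_\theta(\mathbf x_t)$ is a positive martingale. Take $\theta'=\theta\pm N^{-1/2}$. Since $\partial^2_\theta g_\theta=O(N)$,
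$$\log R_t=N^{-1/2}\max_{e\in\mathbf x_t}\big(\pm\partial_\theta g_\theta(e)\big)+O(\log N).$$
By the maximal inequality, the probability that this maximum ever increases by $N^{2/3}$ is at most $N^Ce^{-N^{1/6}}$. ∎

The new columns in $Z'$ and $Z''$ act as auxiliary lines. Let $n'$ be $n-k$ or $n$, and let $\mathbf y$ consist of $k$ edges leaving the rectangle $x\le n'$ to the east. On the cut of $\{x\le n'\}$, the auxiliary lines first absorb $\mathbf y$. They then go straight across the $n'$ columns and $O(k)$ other lines. Let $e_+$ be the north end of column $n$. Then, up to a bounded factor,
$$\text{the new columns absorb }\mathbf y\text{ with weight }\ \Psi_\theta(\mathbf y)\,e^{-kg_\theta(e_+)}.\tag{7}$$

### 4.2 Free paths are straight

The *full lattice* contains all lattice lines of the two or three families. Lemmas 4 and 5 apply to it, on keeping only the lines that meet a given bounded convex region. There $g_\theta=A(\theta)X-B(\theta)\tau+\text{const}+O(1)$.

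At half-integer times the edges occupy the sites $X\in\mathbb Z$ (only the odd sites in model I). A vertex at position $X$ acts on the *block* $\{X-1,X,X+1\}$. At a given time the vertices are $4$ apart, and they shift by $2$ at the next time. In one step the particles of each block may be rearranged arbitrarily within it, with weight bounded above and below. In particular, particles may rest. We number the particles from right to left.

In the *greedy motion*, the particles of each block move to its rightmost sites. It has two properties.

**(G1)** Each particle stays weakly to the right of its position in any other trajectory from the same state. Indeed, suppose this holds at some time and particle $i$ is in the same block in both trajectories. Then the greedy one has no more particles of index at most $i$ in that block, so the order persists.

**(G2)** After $2k$ steps, all $k$ particles move with velocity $2$. Indeed, a particle with velocity $2$ enters each block at its left end. So once particles $1,\dots,i-1$ move this way, they share no block with particle $i$, which reaches velocity $2$ within two more steps.

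**Lemma 6.** *Fix $j$ and $\rho,\eta>0$. Let $\mathbf x,\mathbf y$ be $j$-particle states of the full lattice at times $T$ apart, with $|y_i-x_i|\le(2-\rho)T$ for all $i$. For large $T$ we have $W(\mathbf x,\mathbf y)>0$. The trajectories in which some particle strays more than $\eta T$ from its chord carry a fraction at most $e^{-\gamma T}$ of this weight, where $\gamma=\gamma(j,\rho,\eta)>0$.*

*Proof.* Choose a compact interval $J\subset\widehat\Theta$ with $v(J)\supset[-2+\rho/2,2-\rho/2]$, and put
$$\Lambda(v)=\min_{\theta\in J}\big(B(\theta)-A(\theta)v\big),\qquad \mathcal A(\mathbf x,\mathbf y)=T\sum_i\Lambda\Big(\frac{y_i-x_i}T\Big).$$
The function $\Lambda$ is concave and Lipschitz. For $v\in v(J)$ the minimum is attained where $v(\theta)=v$, and $\Lambda'(v)=-A(\theta)$. So $\Lambda$ is strictly concave on $v(J)$. Concavity gives $\mathcal A(\mathbf x,\mathbf z)+\mathcal A(\mathbf z,\mathbf y)\le\mathcal A(\mathbf x,\mathbf y)$.

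*Upper bound.* We claim that, for every $\varepsilon>0$ and all $T,\mathbf x,\mathbf y$,
$$W(\mathbf x,\mathbf y)\le C_{j,\varepsilon}\,e^{\mathcal A(\mathbf x,\mathbf y)+\varepsilon T}.\tag{8}$$
If both states have diameter at most $R$, take the optimal $\theta$ for particle $1$. Lemma 4 gives
$$W(\mathbf x,\mathbf y)\le\Psi_\theta(\mathbf x)/\Psi_\theta(\mathbf y)\le C_R\,e^{\mathcal A(\mathbf x,\mathbf y)}.\tag{9}$$
This proves (8) for $j=1$.

Suppose (8) holds with constant $C$ for fewer than $j$ particles. Divide time into intervals of length $m$, the last possibly shorter. Call a division time *tight* if the state then has diameter at most $R=10jm$. If an interval has an endpoint that is not tight, some gap there exceeds $10m$. The groups on the two sides of this gap cannot meet during the interval, so the interval has weight at most $C^2e^{\mathcal A+2\varepsilon m}$.

Use (9) between the first and last tight times, if there are any, and use the bound just obtained on all other intervals. Summing over these two times and over the states at the remaining division times gives
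$$W(\mathbf x,\mathbf y)\le C_R(T+2)^2(4T+1)^j\big[C^2(4m+1)^je^{2\varepsilon m}\big]^{T/m+1}e^{\mathcal A(\mathbf x,\mathbf y)}.$$
For large fixed $m$, this is (8) with $3\varepsilon$ in place of $\varepsilon$.

Now suppose particle $i$ is more than $\eta T$ from its chord in a state $\mathbf z$ reached after time $t$. Then $t\ge\eta T/4$, and its mean velocity up to then differs from that of the chord by at least $\eta$. Strict concavity gives
$$\mathcal A(\mathbf x,\mathbf z)+\mathcal A(\mathbf z,\mathbf y)\le\mathcal A(\mathbf x,\mathbf y)-3\gamma T$$
for some $\gamma>0$. By (8), the straying trajectories have total weight at most $e^{\mathcal A(\mathbf x,\mathbf y)-2\gamma T}$ for large $T$.

*Lower bound.* It remains to show that $W(\mathbf x,\mathbf y)\ge e^{\mathcal A(\mathbf x,\mathbf y)-o(T)}$. Let particle $i$ move greedily for $(j-i)\lceil T^{3/4}\rceil$ steps and then rest. Do the same backwards from $\mathbf y$. At a cost $e^{-O(T^{3/4})}$, we may thus assume that all gaps in $\mathbf x$ and $\mathbf y$ are at least $T^{3/4}$. The chord velocities change by $o(1)$.

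Apply Lemma 5 to each particle separately, with $v(\theta)$ equal to its chord velocity. During the last $CT^{2/3}$ steps, steer it directly to its endpoint. This gives paths within $O(T^{2/3})$ of the chord, of total weight at least $\exp(T\Lambda(v(\theta))-O(T^{2/3}))$. The paths of different particles are disjoint, so their weights multiply. ∎

## 5. Proof of Theorem 1

Call $L_\theta$, evaluated at the rescaled position, the *level* of a point. By (6), levels increase from left to right along cuts, up to $O(1/n)$. Put
$$M_j(\theta)=\max_{p_j}L_\theta .$$
We show that $M_j(\theta)\to0$ for each $\theta\in\Theta$. The argument is carried out first for models I and II, and then for model III, where the result for model I is used.

### Step 0. Points of level near zero lie in $\Omega$

For each compact $J\subset\Theta$ there is $\delta_0>0$ such that the following hold for $\theta\in J$.

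**(R1)** $L_\theta\le-2\delta_0$ on the west and north sides of the square, and in model II on all of $\{x\le y\}$.

**(R2)** In model III, for each $k$, w.o.p. the paths $p_1,\dots,p_k$ have level below $-\delta_0$ until all of them have entered the half with diagonals.

Statement (R1) follows from (2). For (R2), let $\mathcal C^{\rm I}$, $\Gamma^{\rm I}$ and $L^{\rm I}$ refer to model I. By §2.1 and the theorem for model I, the parts of $p_1,\dots,p_k$ in the lower half converge to $\mathcal C_-=\mathcal C^{\rm I}\cap\{x+y\le1\}$. In particular they all enter $\Omega$ near $P_*$. As $L_\theta=L^{\rm I}_\theta$ on $\mathcal C_-$, it suffices to show that $L^{\rm I}_\theta<0$ on $\mathcal C_-$ for $\theta<\theta_*$.

Step 3 for model I gives $L^{\rm I}_\theta\le0$ on $\mathcal C^{\rm I}$ for all $\theta$. Equality forces $\partial_\theta L^{\rm I}_\theta=0$, so it occurs only at $\Gamma^{\rm I}(\theta)$. By Step 4 for model I, the value of $x+y$ at $\Gamma^{\rm I}(\theta)$ is nonincreasing in $\theta$. It is analytic, equals $1$ at $\theta_*$, and exceeds $1$ at
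$$\Gamma^{\rm I}(u)=\big(1,\,-r'(\kappa-u)/q(u)\big).$$
Hence it exceeds $1$ for all $\theta<\theta_*$. This proves (R2).

### Step 1. For every $\delta>0$, w.o.p. $M_1(\theta)>-2\delta$

This is a many-path form of Sportiello's doubly refined tangent method (see [A, §1.1]). We may take $\delta$ small. By (2) there is a point $z$ on the south side with $L_\theta(z)=-\delta$. Choose $\theta'>\theta$ so close to $\theta$ that $S_{\theta'}(z)<S_\theta(z)$.

Let $E$ be the event $M_1(\theta)\le-2\delta$. We extend each configuration in $E$ to configurations counted by $Z''$.

Let the paths on the $k$ new rows run east and turn north at $k$ consecutive columns next to $nz$. Crossing a line of parameter $\alpha$ has weight $\beta(\alpha+\kappa-\theta')=1/\beta(\theta'-\alpha)$. So, up to a bounded factor, the new rows have weight
$$\exp\big(kn[S_{\theta'}(z_-)-S_{\theta'}(z)]\big).$$

Apply Lemma 5 to these $k$ particles, with the cuts of the closed sets $\{x\le n\}\cap(\{y\le0\}\cup\{\tau\le t\})$. The resulting trajectories stay at level $-\delta+o(1)$. They therefore never touch $p_1$, and they leave the square to the east. By (6), (7) and Lemma 4, their total weight, including the new columns, is at least a constant times $\exp(kn[S_\theta(z)-S_\theta(z_+)])$.

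Sum over the configurations in $E$ and compare with (5). This gives
$$\mathbb P(E)\le C\exp\big(C_0n-kn[S_\theta(z)-S_{\theta'}(z)]\big).$$
For large fixed $k$ this is exponentially small.

### Step 2. For every $j$ and $\eta>0$, w.o.p. $M_j(\theta)\ge M_1(\theta)-\eta$

We use induction on $j$. Suppose the claim holds for $j$, and take $0<\varepsilon\ll\eta\ll\delta_0$. By Step 1, it suffices to exclude the event that (R2) holds and
$$M_1\ge-\varepsilon,\qquad M_j\ge M_1-\varepsilon,\qquad M_{j+1}\le M_j-2\eta .$$

Choose a point where $p_j$ has level $M_j$. Let $t<t'$ be the nearest half-integer times before and after it at which $p_j$ has level below $M_j-\eta$. They exist by (R1). Let $h=M_j-\eta+O(1/n)$ be the level of $p_j$ at time $t$. At times $t$ and $t'$, the paths $p_1,\dots,p_j$ are in $\Omega$ by Step 0, and their levels lie in $[h,h+\eta+\varepsilon]$ up to $O(1/n)$.

Write $v=v(\theta)$. Between $t$ and $t'$ the level of $p_j$ rises by $\eta$ and falls by $\eta$. By (3),
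$$t'-t\ge(1-o(1))\frac{\eta n}{A'}\Big(\frac1{2-v}+\frac1{2+v}\Big)=(1-o(1))\frac{\eta n}{A'}\cdot\frac4{4-v^2}.$$
So each of the $j$ chords has velocity within $(1+\varepsilon/\eta+o(1))(4-v^2)/4$ of $v$. Since $(4-v^2)/4<2-|v|$, these velocities are bounded away from $\pm2$ when $\varepsilon/\eta$ is small.

Fix $t$ and $t'$, and condition on everything except the trajectory of $p_1,\dots,p_j$ between these times. Consider any trajectory in the full lattice with the same endpoints whose levels, computed from (3), stay above $h-\eta/2$. It stays in $\Omega$. Indeed, each side of $\Omega$ either has low level by (R1), or is parallel to $e_L$ or $e_R$ and so cannot be crossed and recrossed by a directed path. The trajectory also avoids $p_{j+1}$. It is therefore allowed, and its conditional probability is proportional to its free weight.

This class contains all trajectories sufficiently close to the chords. It also contains those realizing our event, in which $p_j$ strays from its chord by a distance of order $n$. By Lemma 6 the event has conditional probability at most $e^{-\gamma n}$. Summing over $t$ and $t'$ completes the induction.

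### Step 3. For every $\theta_0\in\Theta$ and $\delta>0$, w.o.p. $M_1(\theta_0)\le\delta$

**Choice of parameters.** The function $M_1$ is locally Lipschitz, with a deterministic constant. So if $M_1(\theta_0)>\delta$, then $M_1\ge\delta/2$ on a fixed interval $[\theta_0-\delta',\theta_0]\subset\Theta$. Put $\zeta=\delta\delta'/8$. Choose $\bar\theta\in(u,\theta_0-\delta')$ with
$$|S_{\bar\theta}(z_+)-S_u(z_+)|\le\zeta .$$
Next choose a fine partition $\theta_0>\theta_1>\dots>\theta_m=\bar\theta$, then a small $\varepsilon>0$, and finally a large $k$.

Let $E$ be the event that $M_1(\theta_0)>\delta$, that (R2) holds for $k+1$ paths and $J=[\bar\theta,\theta_0]$, and that
$$M_{k+1}(\theta_i)\ge\max(M_1(\theta_i),0)-\varepsilon\qquad\text{for all }i.$$
By Steps 1 and 2, it suffices to bound $\mathbb P(E)$.

Call $p_{k+1}$ the *wall*. It lies in $x\le n-k$. Let $nz_i$ be the first vertex of the wall at which $L_{\theta_i}$ is maximal. Let $t_i$ be its time and $e_i$ the next edge of the wall. On $E$ all $z_i$ lie in $\Omega$, by Step 0. Adding the two maximality inequalities for $z_{i-1}$ and $z_i$ and using (3), we get
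$$(v(\theta_{i-1})-v(\theta_i))(t_i-t_{i-1})\ge0,\qquad\text{so}\qquad t_0\le t_1\le\dots\le t_m.\tag{10}$$
If the partition is fine enough and $\varepsilon$ is small enough, independently of $k$, then on $E$
$$\Sigma:=\sum_{i=1}^m\big(S_{\theta_{i-1}}-S_{\theta_i}\big)(z_i)\ \ge\ \int_{\bar\theta}^{\theta_0}\max(M_1,0)\,d\theta-\zeta\ \ge\ 3\zeta.\tag{11}$$

We use the cuts of the closed sets $U_t=\{x\le n-k,\ \tau\le t\}$. For a configuration $\omega\in E$, let $\mathbf x$ be the state of $p_1,\dots,p_k$ on the cut of $U_{t_0}$. Let $\omega_0$ be $\omega$ with these paths erased after that cut, and let $w(\omega_0)$ be the product of its vertex weights. We compare two ways of completing $\omega_0$.

**Completions in the original model.** The erased paths meet the other paths only at vertices of the wall, and there are at most $3n$ of these. So the weight of a completion is at most $e^{C_1n}w(\omega_0)$ times the free weight of the erased part, where **$C_1$ does not depend on $k$.**

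On the cut of $U_{t_i}$, the state $\mathbf y$ of the $k$ paths lies to the right of $e_i$. By Lemma 4,
$$\Psi_{\theta_{i-1}}(\mathbf y)\ge n^{-C}\exp\big(k(g_{\theta_{i-1}}-g_{\theta_i})(e_i)\big)\,\Psi_{\theta_i}(\mathbf y).$$
Continue the paths north along their columns up to the cut of the set of all vertices. This passes $O(k^2)$ vertices, and the final state has $\Psi_{\theta_m}\ge C^{-1}e^{kg_{\theta_m}(e_+)}$.

Starting from $\Psi_{\theta_0}(\mathbf x)$, apply alternately the identity of Lemma 4 and the last display, for $i=1,\dots,m$. The cuts come in the right order by (10). It follows that the completions have total weight at most
$$e^{C_1n+o(n)}\,w(\omega_0)\,\Psi_{\theta_0}(\mathbf x)\exp\Big(-k\sum_{i=1}^m(g_{\theta_{i-1}}-g_{\theta_i})(e_i)-kg_{\theta_m}(e_+)\Big).\tag{12}$$

**Completions counted by $Z'$, with $\theta=\theta_0$.** Move the particles greedily for $\lceil n^{3/4}\rceil$ steps, stopping each one if it leaves $x\le n-k$. They start at levels at least $M_{k+1}(\theta_0)-O(1/n)$. By (G2) and Step 0 they stay in $\Omega$, and by (G1) they stay to the right of the wall. This motion changes the weight and $\Psi_{\theta_0}$ by factors $e^{o(n)}$.

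Unless all particles have left, (G2) shows that the leftmost one has gained level of order $n^{-1/4}$. All of them are then above the maximal level of the wall by that amount. Continue them using Lemma 5. Their levels drop by at most $O(n^{-1/3})$, so they touch neither the wall nor the north side, and they leave to the east. By (7), these completions have total weight at least
$$e^{-o(n)}\,w(\omega_0)\,\Psi_{\theta_0}(\mathbf x)\,e^{-kg_{\theta_0}(e_+)}.\tag{13}$$

**Comparison.** Each new configuration determines the wall, hence $t_0$, hence $\omega_0$. So no configuration is counted twice. Divide (13) by (12), use (6) and (11), and sum over $\omega_0$:
$$\frac{Z'}Z\ge\mathbb P(E)\exp\big(kn[3\zeta+S_{\bar\theta}(z_+)-S_{\theta_0}(z_+)]-C_1n-o(n)\big).$$
With (4) and the choice of $\bar\theta$, this gives
$$\mathbb P(E)\le\exp\big((C_0+C_1+o(1)-2k\zeta)\,n\big).$$
For large fixed $k$ this is exponentially small.

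### Step 4. From tangent lines to the curve

By Steps 1–3, for all $j$, $\theta\in\Theta$ and $\varepsilon>0$, w.o.p. $|M_j(\theta)|\le\varepsilon$. Let $z$ maximize $L_\theta$ on the rescaled path $p_j$. For small $\varepsilon$, w.o.p. $z\in\Omega$ and
$$|L_\theta(z)|\le\varepsilon,\qquad L_{\theta\pm\sqrt\varepsilon}(z)\le\varepsilon .$$
Taylor's formula gives $\partial_\theta L_\theta(z)=O(\sqrt\varepsilon)$, so $z=\Gamma(\theta)+O(\sqrt\varepsilon)$. Thus $p_j$ passes close to any finite set of points of the arc. As in (10), it does so in order of decreasing $\theta$.

A directed path between two points stays in the parallelogram they span with sides parallel to $e_L$ and $e_R$. So between nearby points of the arc, $p_j$ stays near the arc.

The path starts near $(0,0)$, or in model III enters $\Omega$ near $P_*$, and it ends near $(1,1)$. By §2.2 the two segments of $\mathcal C$ are parallel to $e_R$ and $e_L$. So the first and last parallelograms are thin, and the remaining parts of the path follow these segments. This proves Theorem 1. ∎
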